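\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\KK{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\MM{\mathbb{M}}
\def\LL{\mathbb{L}}
\def\mcO{\mathcal{O}}
\def\mcA{\mathcal{A}}
\def\mcC{\mathcal{C}}
\def\mcD{\mathcal{D}}
\def\mcF{\mathcal{F}}
\def\mcG{\mathcal{G}}
\def\mcH{\mathcal{H}}
\def\mcN{\mathcal{N}}
\def\mcP{\mathcal{P}}
\def\mcT{\mathcal{T}}
\def\sfD{\mathsf{D}}
\DeclareMathOperator{\strel}{\mathsf{strel}}
\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
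\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}

\title[Thick subcategories of relative stable categories]{Thick subcategories of relative stable categories of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We classify all thick subcategories of the relative stable category of a finite $p$-group with coefficients in $\ZZ$, $\ZZ_p$ or $\ZZ/p^n$. For an arbitrary finite group we classify those that are closed under tensoring with permutation modules. Over a field the answer, due to Benson, Carlson and Rickard, is a subset of $\Proj H^*(G,k)$. Over $\ZZ/p^n$ it is a family of subsurfaces of a disc with $n$ punctures, parametrised by $\Proj H^*(G,k)$, together with a specialisation closed subset of a family of projective lines for each simple closed curve in the disc.
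\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite $p$-group and $k$ a field of characteristic $p$. The finite dimensional $kG$-modules can rarely be listed, but one knows exactly when one of them can be built from another using extensions, syzygies and summands. By the theorem of Benson, Carlson and Rickard \cite{BCR}, the thick subcategories of the stable category correspond to the specialisation closed subsets of $\Proj H^*(G,k)$. For a general finite group the same holds for thick subcategories closed under tensoring with permutation modules, which over a field are the tensor ideals.

Benson, Iyengar and Krause \cite{BIK13} studied the relative stable category $\strel RG$ of all finitely generated modules over a commutative coefficient ring $R$, with the extension of this theorem as one of their stated aims. They found that cohomological support is too coarse even for $R=\ZZ$. Several parts of the lattice of thick subcategories have since been described. Baland, Chirvasitu and Stevenson \cite{BCS} determined the radical tensor ideals for $R=\ZZ/p^n$. Lau \cite{Lau} and Barthel \cite{Barthel} treated the subcategory of lattices over a regular ring. Baland and Stevenson \cite{BS} compared $\strel RG$ with the singularity category and, for abelian $G$ and artinian complete intersections $R$, deduced a description of one upper interval of the lattice. Their result shows how little the tensor ideals see. For $R=\ZZ/p^2$ and $G=C_p$ there are four radical tensor ideals, while that interval already consists of all specialisation closed subsets of an affine line.

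In this paper we determine the whole lattice. Let $\mcO$ be a discrete valuation ring with uniformiser $t$ and residue field $k$. To $R=\mcO/t^n$ we attach a disc $D$ with $n$ punctures and one marked point on its boundary. To $R=\mcO$ we attach a disc with infinitely many punctures and two marked points. Each closed curve $\gamma$ in $D$ gives a family of projective lines $\PP_\gamma\to V=\Proj H^*(G,k)$ with two sections $0$ and $\infty$.

\begin{thm*}[\ref{thm_main}]
Let $R=\mcO/t^n$ with $n\geq 2$, or let $R=\mcO$ have characteristic zero. Let $G$ be a finite group whose order is divisible by $p=\operatorname{char}k$. The thick subcategories of $\strel RG$ closed under tensoring with permutation modules, which for a $p$-group are all the thick subcategories, are in order preserving bijection with the following data:
\begin{itemize}
\item a subsurface $\Delta_x$ of $D$ for each $x\in V$, growing under specialisation;
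\item a specialisation closed subset $W_\gamma\subseteq\PP_\gamma$ for each simple closed curve $\gamma$.
\end{itemize}
These are subject to two conditions over each $x\in V$. First, the fibre of $W_\gamma$ contains the generic point, $0$, or $\infty$ exactly when $\Delta_x$ contains $\gamma$ in its interior, borders it on the left, or borders it on the right, respectively. Second, the curves $\gamma$ not interior to $\Delta_x$ for which this fibre contains some other point cross neither each other nor $\Delta_x$.
\end{thm*}

The answer for $\ZZ$ is the product of the answers at the primes dividing $|G|$. For $R=\ZZ/p^2$ and $G=C_p$ one obtains the lattice of thick subcategories of the derived category of a projective line. The lattice also turns out not to distinguish $\ZZ/p^n$ from $\mathbb{F}_p[t]/t^n$.

The surface enters because the derived reduction modulo $t$ of the Auslander algebra of $\mcO/t^n$ is Morita equivalent to a graded gentle algebra $\Lambda$. Together with the Koszul and BGG methods of \cite{BIK11,CI}, this turns the problem into one about $\Lambda$ with coefficients in a polynomial ring. We then describe the $2$-periodic fibres, and finally decide which collections of fibres fit together. The last step rests on explicit degenerations of band objects as their parameter tends to $0$ or $\infty$.

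We rely on the surface models of Haiden, Katzarkov and Kontsevich \cite{HKK} and of Opper, Plamondon and Schroll \cite{OPS}. Deformations similar to ours appear in work of Evans and Lekili \cite{EL} on relative Fukaya categories. Page \cite{Page} classified thick subcategories generated by strings for ungraded gentle algebras; we need bands, in the periodic setting, and argue differently. The fibrewise approach follows Antieau and Stevenson \cite{AS}, who carried it out for Dynkin quivers.

Section~\ref{sec_prelim} contains the reduction to elementary abelian groups and the facts we need about curves. Section~\ref{sec_comparison} introduces $\Lambda$, and Section~\ref{sec_fibres} treats the fibres. The classification and its applications are in Section~\ref{sec_main}. An appendix records three general lemmas on thick subcategories in families.

\section{Preliminaries}\label{sec_prelim}

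Throughout, $\mcO$ is a discrete valuation ring with uniformiser $t$ and residue field $k$ of characteristic $p$, we put $R_i=\mcO/t^i$, and $G$ is a finite group of order divisible by $p$. The coefficient ring is either $R=R_n$ with $n\geq2$, in which case we set $m=1$, or $R=\mcO$ of characteristic zero, in which case we set $m=2$. In the second case $n\geq 2$ is an auxiliary integer which tends to infinity in Section~\ref{sec_main}. Gradings are cohomological, modules over dg algebras are right modules, and unadorned tensor products are over $k$. We often use that $\thick(\cone f)=\thick(M)$ when $f\colon M\to\Sigma^dM$ is nilpotent.

\subsection{Relative stable categories}

The finitely generated $RG$-modules and the $R$-split exact sequences form a Frobenius category. Its projectives, called weakly projective modules, are the summands of modules induced from the trivial subgroup, and its stable category is $\strel RG$; see \cite{BIK13}. Morphisms in $\strel RG$ are annihilated by $|G|$, so $t$ acts nilpotently. A \emph{thick submodule} is a thick subcategory closed under tensoring with permutation modules, that is, under $\Ind_H^G\Res_H^G$ for all subgroups $H$.

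\begin{lem}\label{lem_elementary}
If $G$ is a $p$-group then every thick subcategory of $\strel RG$ is a submodule. For any $G$, the map $\mcT\mapsto(\thick(\Res_E\mcT))_E$, where $E$ runs over the elementary abelian $p$-subgroups, is an isomorphism from the poset of thick submodules to the poset of families $(\mcT_E)$ of thick subcategories such that $\mcT_{E'}=\thick(\varphi^*\mcT_E)$ for every map $\varphi\colon E'\to E$ induced by conjugation in $G$.
\end{lem}
\begin{proof}
Tensoring with a module $M$ takes exact sequences of $\mcO G$-lattices to $R$-split ones. Every finitely generated $\mcO G$-module has a finite resolution by lattices, so we get an exact functor $\sfD^b(\mcO G)\to\strel RG$. It sends $k[G/H]$ to the cone of $t$ on $\Ind_H^G\Res_H^GM$, which generates the same thick subcategory as $\Ind_H^G\Res_H^GM$. For a $p$-group we have $k[G/H]\in\thick(k)$, and the first claim follows.

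For any $G$, Carlson \cite{Carlson} showed that $k$ lies in the thick subcategory of $\sfD^b(kG)$ generated by the $k[G/E]$. So $M$ lies in the thick subcategory generated by the $\Ind_E^G\Res_E^GM$, and a submodule $\mcT$ is generated by the $\Ind_E^G\mcT_E$. Conversely, given a compatible family, the Mackey formula and the first claim show that the $\Ind_E^G\mcT_E$ generate a submodule whose associated family is the given one.
\end{proof}

\subsection{Curves and subsurfaces}\label{sec_curves}

Let $\Pi$ be a Fuchsian group such that $\mathbb{H}^2/\Pi$ is a sphere with $n$ cusps and one funnel. Adding the ideal boundary of the funnel gives a punctured disc $D$. On $\partial D$ place $m$ \emph{marked points} and $m$ \emph{stops}, alternately. In the circle $\partial\mathbb{H}^2$, let $\MM$ be the set of lifts of marked points, and let $\LL$ be the union of the limit set of $\Pi$ and the lifts of the stops. Then $\LL$ is compact and disjoint from $\MM$, and between any two points of one of these sets lies a point of the other.

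An \emph{arc} is the image in $D$ of a geodesic with both ends in $\MM$. A \emph{closed curve} is the image of the axis of a hyperbolic element. Both are called \emph{curves}. A \emph{line} is a geodesic in $\mathbb{H}^2$ with both ends in $\LL$. It is \emph{tame} if it is an axis or joins two stops. To \emph{cross} means to meet transversally in $\mathbb{H}^2$, after choosing suitable lifts. A curve is \emph{simple} if it does not cross itself. Moving both ends of a lift of an arc $c$ back to the preceding stops gives a tame line $c^-$, and every line joining two stops has this form.

\begin{defn}
Let $Y$ be a finite set of curves. A curve $c$ is \emph{enclosed} by $Y$ if every line that crosses $c$, or is a lift of $c$, crosses a curve of $Y$. We write $\Delta(Y)$ for the set of curves enclosed by $Y$. A \emph{subsurface} is a set $\Delta$ of curves which is the union of the sets $\Delta(Y)$ with $Y\subseteq\Delta$ finite.
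\end{defn}

To see the geometry in this definition, form the union of all lifts of curves in $Y$, including the marked endpoints. Discard the connected components which consist of a single axis. The closed convex hulls of the other components are the \emph{pieces} of $Y$. Their image in $D$ is what is usually called the subsurface filled by $Y$, and the next lemma says that $\Delta(Y)$ is the set of curves inside it.

\begin{lem}\label{lem_pieces}
Distinct pieces have disjoint interiors. An arc is enclosed by $Y$ if and only if it has a lift in a piece, and a closed curve is enclosed by $Y$ if and only if it has a lift in the interior of a piece. In particular, $\Delta(Y)$ is a subsurface, and it does not change if we remove from $Y$ the closed curves that cross no member of $Y$.
\end{lem}
\begin{proof}
Let $P$ be the hull of a component $C$, let $(x,y)$ be a complementary interval of the ideal boundary of $P$, and consider the side of $P$ joining $x$ to $y$. A lift crossing this side would separate $C$, hence meet $C$, hence lie in $P$. So there is no such lift, and every other component lies in one of the two closed half-planes bounded by this side. The first claim follows. If $x$ or $y$ is marked, move it to the nearest stop in $(x,y)$. Unless the two ends now coincide, we obtain a line $\ell_{xy}$ which still crosses no curve of $Y$.

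Suppose $c$ lies in $P$ in the stated sense. A line crossing or equal to the relevant lift of $c$ has points of $C$ on both sides, so it crosses a member of $C$.

Conversely, let $c$ be enclosed. If $c$ is closed then it crosses a curve of $Y$. If $c$ is an arc with endpoint $a$, it crosses the line joining the two stops next to $a$, so some lift of a curve of $Y$ ends at $a$. In both cases a lift of $c$ meets a component $C$. This component is not a single axis, since that would be a line crossing $c$ and no curve of $Y$. For the same reason $c$ crosses none of the lines $\ell_{xy}$, so the lift lies in $P$. If $c$ is closed then the lift is not a side, because it crosses a curve of $Y$.
\end{proof}

Let $U$ be a component of the complement in $\mathbb{H}^2$ of the lifts of $Y$. It is convex, and
\begin{equation}\label{eq_limit}
\text{every limit point of $\Pi$ in $\overline U$ is a limit point of the stabiliser $\Pi_U$.}
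\end{equation}
Indeed, a ray in $U$ towards such a point either runs into a cusp, whose stabiliser preserves $U$, or has infinitely many translates meeting a fixed compact set, and that set meets only finitely many translates of $U$. Recall also that the pairs of fixed points of hyperbolic elements of a Fuchsian group are dense among pairs of distinct limit points.

\begin{lem}\label{lem_dense}
The tame lines crossing no curve of $Y$ are dense among all lines crossing no curve of $Y$. Hence it suffices to use tame lines in the definition of $\Delta(Y)$.
\end{lem}
\begin{proof}
Such a line is either a lift of a curve of $Y$ or lies in some $U$ as above. If both its ends are limit points, approximate it by axes of elements of $\Pi_U$. If exactly one end is a stop, approximate the other end by $\Pi_U$-translates of that stop.
\end{proof}

We identify the circle with $\RR/\ZZ$ and use real numbers to name its points. A hyperbolic element $g$ acts on $\RR$ through its unique lift with fixed points. Let $g^-<g^+<g^-+1$ be repelling and attracting fixed points, and put $I_g=(g^-,g^+)$ and $J_g=(g^+,g^-+1)$. A pair of marked points $(a,b)$ \emph{straddles} $g$ if $a<ga<gb<b<a+1$. Up to integer translation this means that $a\in I_g$ and $b\in J_g$.

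\begin{defn}\label{defn_border}
Let $g$ be a primitive hyperbolic element. A piece \emph{borders} $g$ if it contains the axis of $g$ and has an ideal point in $I_g$. A subsurface borders $g$ if a piece of one of its finite subsets does. For each closed curve $\gamma$ we fix a primitive element $g_\gamma$ representing it. Bordering $\gamma$ \emph{on the left} or \emph{on the right} means bordering $g_\gamma$ or $g_\gamma^{-1}$ respectively.

A \emph{witness} for $g$ is either an arc $(a,ga)$ with $a\in I_g$, or the closed curve represented by $gh$, where $h$ is conjugate to $g^{-1}$ and some pair $(a,b)$ straddling both $g$ and $h$ satisfies
\begin{equation}\label{eq_witness}
hb<ga\qquad\text{and}\qquad g^{-1}a+1<h^{-1}b.
\end{equation}
\end{defn}

In the second case $(h^{-1}a,h^{-1}b)$ straddles $gh$, so $gh$ is hyperbolic. It is primitive because a non-trivial commutator in a free group is not a proper power \cite{Sch}. From \eqref{eq_witness} we get $(gh)^-\in(g^{-1}a,a)$, $h^+\in(a,ga)$ and $(gh)^+\in(ga,g^2a)$. Thus the axis of $gh$ separates $h^+$ from $g^+$.

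\begin{lem}\label{lem_collar}
Let $Y$ be a finite set of curves and $g$ a primitive hyperbolic element.
\begin{itemize}
\item[$(1)$] If a piece of $Y$ borders $g$, then $\Delta(Y)$ contains a witness for $g$.
\item[$(2)$] Suppose that no piece of $Y$ borders $g$ and that the axis of $g$ crosses no curve of $Y$. Then $g$ has a witness $c$ which is either an arc such that $c^-$ crosses no curve of $Y$, or a closed curve which is not in $Y$ and crosses no curve of $Y$.
\end{itemize}
\end{lem}
\begin{proof}
We first show that a subgroup which contains $g$ and has a limit point in $I_g$ contains an element $h$ as in Definition~\ref{defn_border}. Such a subgroup is non-elementary, so it contains a hyperbolic $\delta$ with both fixed points in $I_g$. Put $h=\delta^jg^{-1}\delta^{-j}$, fix $b\in J_g$, and choose $a\in I_h=\delta^jJ_g$. As $j\to\infty$ the interval $I_h$ and the points $h^{\pm1}b$ of the circle converge to $\delta^+$. Since $g^{-1}\delta^+<\delta^+<g\delta^+$, the inequalities \eqref{eq_witness} hold for large $j$.

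(1) Let $P$ border $g$. The interiors of $P$ and $gP$ meet, so $gP=P$. Some lift in $P$ of a curve of $Y$ has an end $a\in I_g$. If $a$ is marked, take the arc $(a,ga)$. Otherwise $a$ is a limit point of the stabiliser of $P$, so we can choose $h$ in this stabiliser. The axis of $gh$ lies in $P$ and separates two ideal points of $P$, so it lies in the interior.

(2) Let $U$ be the complementary component containing the points close to the axis on the side of $I_g$. Then $g\in\Pi_U$. If $\overline U$ contains a stop $s\in I_g$, take the arc $c$ with $c^-=(s,gs)$. If $\overline U$ contains a limit point in $I_g$, then by \eqref{eq_limit} we can choose $h\in\Pi_U$, and the axis of $gh$ lies in $U$.

In the remaining case every point of $\LL\cap I_g$ is cut off from $U$ by a lift with both ends in $I_g$. By compactness finitely many $\langle g\rangle$-orbits of such lifts suffice. The outermost of these form a sequence running from $g^-$ to $g^+$ in which neighbours cross or share a marked point. The piece containing them borders $g$, a contradiction.
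\end{proof}

\section{A comparison theorem for elementary abelian groups}\label{sec_comparison}

This section translates the problem into one about a gentle algebra. Let $\mcA$ be the additive closure of $R_1,\dots,R_n$, together with $\mcO$ if $m=2$. Let $\mcC(G)$ be the triangulated subcategory of $\strel RG$ formed by the modules whose underlying $R$-module is in $\mcA$. For $m=1$ this is all of $\strel RG$. For $m=2$ these subcategories exhaust $\strel RG$ as $n$ grows.

Put $e=2n+m-1$ and $v(j)=\lceil j/2\rceil$ for $1\leq j\leq e$. Let $\Lambda_\mcO$ be the dg $\mcO$-algebra given by the quiver with vertices $1,\dots,v(e)$ and arrows
\begin{displaymath}
\rho_j\colon v(j+1)\longrightarrow v(j)\quad\text{of degree }(-1)^j\qquad(1\leq j<e),
\end{displaymath}
with relations $\rho_j\rho_l=0$ for $l\neq j+1$, and with differential $\partial\rho_{2i-1}=t\,1_i$ and $\partial\rho_{2i}=0$. Here $1_i$ is the idempotent at the vertex $i$. The $1_i$ and the paths $\rho_{jl}=\rho_j\cdots\rho_{l-1}$ with $j<l$ form an $\mcO$-basis. The reduction $\Lambda=\Lambda_\mcO/t$ is a graded gentle algebra with zero differential.

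For $1\leq i\leq n$ let $T_i$ be the complex $R_{i-1}\xrightarrow{t}R_i$ in degrees $-1$ and $0$. If $m=2$ let $T_{n+1}$ be $\mcO$ in degree $-1$. The sum $T$ of these complexes generates $\mathsf{K}^b(\mcA)$. We let $\rho_{2i-1}$ act on $T_i$ by the projection $R_i\to R_{i-1}$. We let $\rho_{2i}\colon T_{i+1}\to T_i$ act by the identity of $R_i$, or by the projection $\mcO\to R_n$ when $i=n$.

\begin{lem}\label{lem_gentle}
This defines a quasi-isomorphism of dg algebras $\Lambda_\mcO\to\End_\mcO(T)$.
\end{lem}
\begin{proof}
The relations and the formulas for $\partial$ hold by inspection. The complex $\Hom(R_l,T_i)$, for $i\leq n$, is acyclic if $l<i$. If $l\geq i$, or if $R_l$ is replaced by $\mcO$, its cohomology is $k$, spanned by the projection onto $R_i$. So for $i,j\leq n$ the cohomology of $\Hom(T_j,T_i)$ is zero if $j<i$ and is spanned over $k$ by the identity if $j=i$. If $j>i$ it has a $k$-basis consisting of the projection $T_j\to T_i$, in degree $0$, and the projection $R_{j-1}\to R_i$, in degree $1$.

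The first two cases visibly agree with $1_i\Lambda_\mcO1_j$. In the third, write $\eta_i=\rho_{2i-1}$ and $q=\rho_{2i,2j-1}$. Then $1_i\Lambda_\mcO1_j$ has basis $q,\eta_iq,q\eta_j,\eta_iq\eta_j$, and is a shifted Koszul complex on $(t,t)$. Its cohomology has $k$-basis $\eta_iq+q\eta_j$ and $q$, and these act as the two projections. If $m=2$ and $i\leq n$, then $1_i\Lambda_\mcO1_{n+1}$ is a shifted Koszul complex on $t$ whose cohomology is spanned by the projection $\mcO\to R_i$. The remaining Hom complexes are $\mcO$ and $0$ on both sides.
\end{proof}

For $M\in\mcC(G)$ we put $\Phi M=\Hom_\mcO(T,M)\otimes^{\mathbf L}_\mcO k$, a dg module over $\Lambda\otimes kG$. The next lemma, a variant of an argument in \cite{CI}, shows that such reductions lose no thick subcategories.

\begin{lem}\label{lem_koszul}
Let $z$ be a central cycle of degree zero in a dg algebra $B$, and let $f\colon B\to B'=B\langle\xi\rangle$ adjoin an exterior variable with $\partial\xi=z$. Let $\mcD\subseteq\sfD(B)$ be a thick subcategory on whose objects $z$ is nilpotent. Then $\mcT\mapsto\thick(f^*\mcT)$ is an isomorphism from the lattice of thick subcategories of $\mcD$ to that of $\thick(f^*\mcD)$.
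\end{lem}
\begin{proof}
For $M\in\mcD$, the object $f_*f^*M$ is the cone of $z$, so it generates $\thick(M)$. The kernel of $B'\otimes_BB'\to B'$ is generated by $\xi\otimes1-1\otimes\xi$ and is isomorphic to $\Sigma B'$ as a bimodule. So there is a natural triangle
\begin{displaymath}
\Sigma N\longrightarrow f^*f_*N\longrightarrow N\stackrel{\chi}{\longrightarrow}\Sigma^2N.
\end{displaymath}
The counit splits for $N=f^*M$, so $\chi$ vanishes on such objects. Hence $\chi$ is nilpotent on every $N\in\thick(f^*\mcD)$, and $f^*f_*N$ generates $\thick(N)$. Thus $f_*$ induces the inverse map.
\end{proof}

Let $E$ be elementary abelian with basis $g_1,\dots,g_r$. Put $z_i=g_i-1\in kE$ and $S=k[u_1,\dots,u_r]$, with $u_i$ of degree $2$. For a dg module $N$ over $\Lambda\otimes kE$ define a dg module over $\Lambda\otimes S$ by
\begin{equation}\label{eq_psi}
\Psi N=\Bigl(\bigl(N\otimes\textstyle\bigwedge(\xi_1,\dots,\xi_r)\bigr)[[u_1,\dots,u_r]],\ \ d_N+\sum_iz_i\frac{\partial}{\partial\xi_i}+\sum_iu_iz_i^{p-1}\xi_i\Bigr),
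\end{equation}
where $\xi_i$ has degree $-1$ and the completion is degreewise. Up to a shift, this is $\RHom_{kE}(k,N)$ computed from the tensor product of the periodic resolutions of $k$, and $u_i$ acts as the Bockstein of the class dual to $g_i$. We accordingly view $S$ as a subring of $H^*(E,k)$. For a module $M$ we abbreviate $\Psi\Phi M$ to $\Psi M$, and for a graded ring $A$ we write $\mcP_A=\Perf(\Lambda\otimes A)$.

\begin{thm}\label{thm_comparison}
The lattice of thick subcategories of $\mcC(E)$ is isomorphic to the lattice of thick subcategories of $\mcP_S$ containing $\Lambda\otimes k$. The isomorphism takes $\thick(M)$ to $\thick(\Psi M,\Lambda\otimes k)$.
\end{thm}
\begin{proof}
Let $\Gamma$ be the endomorphism ring of the sum of the indecomposables of $\mcA$. It has global dimension at most two, because $\mcA$ is closed under submodules. The Frobenius category defining $\mcC(E)$ is equivalent to the category of finitely generated $\Gamma E$-modules that are projective over $\Gamma$, and weakly projective modules correspond to projective ones. So $\mcC(E)\simeq\sfD^b(\Gamma E)/\Perf\Gamma E$ by \cite{KV}.

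Let $\mcD\subseteq\sfD^b(\Gamma E)$ consist of the complexes with cohomology of finite length, and write $M/\!\!/t$ for the cone of $t$ on $M$. Since $t$ is nilpotent on the quotient, a thick subcategory containing $\Gamma E$ contains $M$ if and only if it contains $M/\!\!/t$. Therefore thick subcategories of $\mcC(E)$ correspond to thick subcategories of $\mcD$ containing $\Gamma E/\!\!/t$. The simple $\Gamma E$-modules have trivial $E$-action and are perfect over $\Gamma$, so $\mcD$ is generated by $\Gamma/\!\!/t$ with trivial action.

By Lemma~\ref{lem_gentle} there is an equivalence $\sfD(\Gamma E)\simeq\sfD(\Lambda_\mcO E)$ taking a module $M$ to $\Hom_\mcO(T,M)$. Apply Lemma~\ref{lem_koszul} to $t$, noting that $\Lambda_\mcO E\langle\xi\rangle\to\Lambda\otimes kE$ is a quasi-isomorphism, and then to $z_1,\dots,z_r$. The Koszul algebra $kE\langle\xi_1,\dots,\xi_r\rangle$ is quasi-isomorphic to its exterior subalgebra $L$ on the elements $z_i^{p-1}\xi_i$. So the thick subcategories of $\mcD$ correspond to those of $\thick(\Lambda\otimes k)\subseteq\sfD(\Lambda\otimes L)$.

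The BGG functor $\RHom_L(k,-)$ takes $\Lambda\otimes k$ to $\Lambda\otimes S$ and is bijective on their graded endomorphism rings. It therefore identifies the last category with $\mcP_S$. The composite of all these functors is $\Psi$, and it takes $\Gamma E$ to a generator of $\thick(\Lambda\otimes k)\subseteq\mcP_S$.
\end{proof}

\section{A generation theorem for the fibres}\label{sec_fibres}

Fix an algebraically closed field $K$ of infinite transcendence degree over $k$. Put $\KK=K[u^{\pm1}]$, with $u$ of degree $2$, and $\mcF=\Perf(\Lambda\otimes\KK)$. This category is $2$-periodic. Scalars are tacitly multiplied by the power of $u$ that makes a formula homogeneous, and in $\mcF$ we write $\Hom^*=\Hom^0\oplus\Hom^1$. Our aim is to decide when one object of $\mcF$ builds another.

\subsection{Strings and bands}

Choose a marked point of $D$ and disjoint simple arcs $c_1,\dots,c_n$ from it to itself, with $c_i$ surrounding only the $i$th puncture. If $m=2$, add an arc $c_{n+1}$ to the other marked point. We arrange that the $e$ ends at the chosen point belong, in order, to $c_{v(1)},\dots,c_{v(e)}$. Then $\rho_{jl}$ is the angle from the $l$th end to the $j$th.

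The lifts of the $c_i$ form a tree with vertex set $\MM$. Its edges and angles form a graded category $\widetilde\Lambda$, on which $\Pi$ acts freely with quotient $\Lambda$. The push-down functor $\pi\colon\Perf\widetilde\Lambda\to\Perf\Lambda$ satisfies
\begin{equation}\label{eq_cover}
\Hom^*(\pi X,\pi X')=\textstyle\bigoplus_{g\in\Pi}\Hom^*(gX,X').
\end{equation}
A reduced edge path has a \emph{string complex}, with one shifted projective for each edge and with differential given by the angles between consecutive edges.

A finite subtree is a dissection of a disc, so its perfect derived category is that of a quiver of type $A$. We use the standard description of this category by chords of a polygon \cite{HKK,OPS} and take the union over all finite subtrees. For a suitable orientation of the circle the result is as follows. The indecomposables of $\Perf\widetilde\Lambda$ are objects $X(a,b)$, indexed by marked points $a<b<a+1$ in $\RR$, where $X(a,b)$ is a shift of the string complex of the path from $a$ to $b$. We have $\Sigma X(a,b)=X(b,a+1)$. The space $\Hom(X(a,b),X(a',b'))$ is zero unless
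\begin{displaymath}
a\leq a'<b\leq b'<a+1,
\end{displaymath}
and then it is spanned by a \emph{canonical map}. Canonical maps compose to canonical maps whenever the relevant space is non-zero. Setting $X(a,a)=X(a,a+1)=0$, for $a\leq a'\leq b\leq b'\leq a+1$ they form a homotopy cartesian square, that is, a triangle
\begin{equation}\label{eq_square}
X(a,b)\longrightarrow X(a',b)\oplus X(a,b')\longrightarrow X(a',b')\longrightarrow.
\end{equation}

Let $g$ be hyperbolic. Then $gX(a,b)$ is a shift of $X(ga,gb)$, and the shift is independent of $(a,b)$ because $g$ preserves non-zero morphisms. This shift is even. To see this, orient each edge away from its odd numbered end. The degree of $\rho_{jl}$ is even exactly when its two edges both point towards, or both point away from, their common vertex. The same rule holds for the $X(a,b)$, viewed as chords oriented from $a$ to $b$, and $\Pi$ preserves the orientation of the edges. So we may write $gX(a,b)\cong\Sigma^{2w(g)}X(ga,gb)$. The integer $w(g)$ is invariant under conjugation, and $w(g^{-1})=-w(g)$.

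From now on we omit $\pi$, and extension of scalars to $\KK$, from the notation. For $(a,b)\in I_g\times J_g$ we obtain isomorphisms $\theta_g\colon X(a,b)\to X(ga,gb)$ of degree $2w(g)$ in $\Perf\Lambda$. As $I_g\times J_g$ is a directed poset, they can be scaled so as to commute with the canonical maps, and they are then unique up to a common scalar. Define
\begin{displaymath}
\alpha_g,\beta_g\colon X(a,b)\longrightarrow X(ga,b)
\end{displaymath}
as follows: $\alpha_g$ is the canonical map, and $\beta_g$ is $\theta_g$ followed by the canonical map. Equivalently, $\beta_g$ is the canonical map to $X(a,g^{-1}b)$ followed by $\theta_g$. For primitive $g$ and $\lambda\in K^\times$ put
\begin{displaymath}
B(g,\lambda)=\cone(\alpha_g-\lambda\beta_g)\in\mcF.
\end{displaymath}

\begin{lem}\label{lem_independent}
Up to isomorphism, $B(g,\lambda)$ is independent of the straddling pair $(a,b)$.
\end{lem}
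\begin{proof}
Let $a\leq a'\leq ga$. Consider the square whose rows are the canonical maps $X(a,b)\to X(a',b)$ and $X(ga,b)\to X(ga',b)$. With the maps $\beta_g$ as columns it is homotopy cartesian, by \eqref{eq_square}. With the maps $\alpha_g$ as columns it has a diagonal filler $d\colon X(a',b)\to X(ga,b)$. Changing the middle term of the triangle by the automorphism $(y,z)\mapsto(y,dy-\lambda z)$ shows that the square with columns $\alpha_g-\lambda\beta_g$ is homotopy cartesian. So its columns have isomorphic cones \cite[Lemma~1.4.4]{Neeman}. The same argument with the roles of $\alpha_g$ and $\beta_g$ exchanged moves $b$ to any $b'$ with $b\leq b'\leq g^{-1}b$.
\end{proof}

Replacing $g$ by $g^{-1}$ and $(a,b)$ by $(b,a+1)$ exchanges $\alpha$ and $\beta$, up to suspension and scalars. So we may scale the $\theta_g$ in such a way that $B(g,\lambda)$ depends only on the conjugacy class of $g$ and $B(g^{-1},\lambda)\cong\Sigma B(g,\lambda^{-1})$. We write $B(\gamma,\lambda)=B(g_\gamma,\lambda)$ and $w(\gamma)=w(g_\gamma)$. The objects $X(a,b)$ and $B(\gamma,\lambda)$ of $\mcF$, taken up to suspension, are the \emph{curve objects}. An arc carries one curve object and a closed curve carries a family indexed by $K^\times$.

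\begin{prop}\label{prop_objects}
Every object of $\mcF$ generates the same thick subcategory as some finite set of curve objects.
\end{prop}
\begin{proof}
We follow the method of \cite[Section~4]{HKK}; for $\ZZ/2$-gradings see also \cite{AuS}. Every object is represented by a homotopically projective dg module $\bigoplus_iV_i\otimes1_i\Lambda$, where the $V_i$ are finite dimensional $\ZZ/2$-graded $K$-vector spaces and the differential $\sum_{j<l}d_{jl}\rho_{jl}$ lies in the radical. (This property passes to summands, as the null-homotopic endomorphisms of such a module form a nilpotent ideal.) Let $W_j$ be $V_{v(j)}$ with parity shifted by $j$. The $d_{jl}$ make $\bigoplus_jW_j$ into a filtered complex. An isomorphism of dg modules is the same as an isomorphism of filtered complexes whose diagonal entries at $2i-1$ and $2i$ agree.

A filtered complex over a field is a sum of complexes of dimension one or two. Its spectral sequence gives a filtration of each $W_j$ and isomorphisms between certain pairs of subquotients. An isomorphism of the graded pieces lifts to the filtered complexes exactly when it respects these data. So we have to classify finite collections of vector spaces, namely the even and odd parts of the $V_i$, each with two filtrations (one of them trivial if $i=n+1$), together with isomorphisms between some disjoint pairs of subquotients.

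By the theorem of Nazarova and Roiter \cite{NR}, in the form given in \cite[Section~4]{HKK}, such a system is a direct sum of strings and bands. A string is a finite sequence of one-dimensional spaces, each sitting in one step of each filtration, with neighbours identified. A band is a non-periodic cyclic sequence of spaces of this kind, of arbitrary dimension, whose monodromy is an invertible Jordan block. In our setting the strings give the objects $X(a,b)$. In a band the parity of each term is determined, up to a common shift, by the direction in which its edge is traversed. So the bands give the analogues of string complexes for primitive cyclically reduced words in the $c_i$.

Consider such a band complex. Suppose first that no edge in the word is the source of both adjacent angles. Then all angles point the same way round the cycle. Since $\rho_{jl}$ never increases the vertex, the word is $c_i^{\pm1}$ and the differential is an invertible matrix times $\rho_{2i-1}$. This complex is acyclic but not contractible, so it is not a summand of a homotopically projective module.

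Hence some edge is the source of both angles. Lift it to an edge $(a,b)$ of the tree, and let $g$ be the element obtained by reading the word from $a$. The rest of the word lifts to the path from $b$ to $ga$. The two angles give morphisms to its string complex from the edges $(a,b)$ and $(ga,gb)$. They are non-zero, as their cones are indecomposable. This forces $a<ga<gb<b<a+1$, and the two morphisms are non-zero multiples of $\alpha_g$ and $\beta_g$. So the band complex is, up to shift, the cone of $1\otimes\alpha_g-J\otimes\beta_g$ for a Jordan block $J$ with some eigenvalue $\lambda\neq0$. This triangular matrix is invertible in a Verdier quotient if and only if $\alpha_g-\lambda\beta_g$ is. Thus its cone generates the same thick subcategory as $B(g,\lambda)$.
\end{proof}

The proof also shows that each $B(g,\lambda)$ is a band complex of rank one on the cyclic word of $g$.

\subsection{Supports of homological functors}

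Let $\mcH=\Hom^*(Z,-)$, computed in $\mcF$ or in a Verdier quotient of $\mcF$, and write $\mcH(a,b)=\mcH(X(a,b))$. Let $Q\subseteq\MM$ be finite, and call the components of its complement in the circle \emph{gaps}. The chords with ends in $Q$ span a copy $\mcD_Q$ of the derived category of type $A_{|Q|-1}$ inside $\Perf(\widetilde\Lambda\otimes K)$. Every homological functor on such a category is a direct sum of representable functors, since every representation of a Dynkin quiver is a direct sum of finite dimensional ones. The functor $\Hom^*(X(a,b),-)$ on $\mcD_Q$ is non-zero on exactly those chords which separate the gap preceding $a$ from the gap preceding $b$.

We can therefore describe $\mcH$ on $\mcD_Q$ by a set of \emph{strands}, each joining two distinct gaps. The strands crossing $(a,b)$ form a basis of $\mcH(a,b)$. The canonical map $\mcH(a,b)\to\mcH(a',b')$ preserves the strands running from $(a',b)$ to $(b',a+1)$ and kills the others. In particular, whether two given intervals are joined by a strand is unaffected by enlarging $Q$.

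Let $\supp\mcH$ be the set of lines $\ell$ such that, for each $Q$ separating the ends of $\ell$, some strand joins the gaps containing these ends. This set is closed and $\Pi$-invariant. By compactness of $\LL$, two gaps are joined by a strand if and only if they are joined by a line of $\supp\mcH$.

\begin{lem}\label{lem_representable}
If $Z$ is the object on an arc $c$, then $\Hom^*_\mcF(Z,-)$ has one strand for each translate of $c^-$ with ends in different gaps. If $Z=B(\gamma,\mu)$, the same holds with the lifts of $\gamma$. In each case these lines form the support.
\end{lem}
\begin{proof}
The first case follows from \eqref{eq_cover}. In the second, the pull-back of the band complex to $\widetilde\Lambda$ is the sum, over the lifts of $\gamma$, of the corresponding two-sided infinite string complexes. Only finitely many edges of the tree have non-zero maps to the terms of the $X(a,b)$ with ends in $Q$. So on $\mcD_Q$ each infinite string may be replaced by a long finite substring, whose ends lie in the same gaps as the ends of the lift. The last claim holds because these families of lines are locally finite.
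\end{proof}

\begin{lem}\label{lem_vanishing}
Let $\mcH$ be as above and let $\lambda\in K^\times$.
\begin{itemize}
\item[$(1)$] $\mcH$ vanishes on an arc if and only if no line of $\supp\mcH$ crosses it.
\item[$(2)$] If a line of $\supp\mcH$ crosses $\gamma$, then $\mcH(B(\gamma,\lambda))\neq0$.
\item[$(3)$] If no line of $\supp\mcH$ crosses $\gamma$ or is a lift of $\gamma$, then $\mcH(B(\gamma,\lambda))=0$.
\item[$(4)$] If $\gamma$ is simple and $\mu\neq\lambda$, then $\Hom^*_\mcF(B(\gamma,\mu),B(\gamma,\lambda))=0$.
\end{itemize}
\end{lem}
\begin{proof}
Part (1) is immediate. Put $g=g_\gamma$. For (2), Lemma~\ref{lem_independent} lets us choose $(a,b)$ so that the line runs from $(a,ga)$ to $(b,g^{-1}b)$. The corresponding strand is a non-zero element of $\mcH(a,b)$ killed by both $\alpha_g$ and $\beta_g$.

We prove (3) and (4) together, taking $\mcH=\Hom^*_\mcF(B(\gamma,\mu),-)$ in (4). In both cases no line of the support crosses the axis of $g$, and the axis is not a limit of other lines of the support. Fix $(a,b)$ straddling $g$. There is an integer $N$ such that each line of the support which crosses $(a,b)$, other than the axis, has both ends in $(g^{-N}a,g^Na)$ or both ends in $(g^Nb,g^{-N}b)$. For otherwise, translates of such lines by powers of $g$ would converge to the axis.

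Consider the commuting operators $\alpha_g$ and $\beta_g$ between the spaces $\mcH(g^ia,b)$. The strands of the first kind span $\ker\alpha_g^N$, and $\beta_g$ is bijective on these kernels. The strands of the second kind span $\ker\beta_g^N$, and $\alpha_g$ is bijective on these. By nilpotence, $\alpha_g-\lambda\beta_g$ is bijective on both. This proves (3), where there are no other strands. In (4) the quotient by the two kernels is one-dimensional, spanned by the axis, and both $\alpha_g$ and $\beta_g$ are bijective on it. So there is exactly one $\lambda$ with $\mcH(B(\gamma,\lambda))\neq0$, and it must be $\mu$.
\end{proof}

Combining the two lemmas gives, for a curve object $X$ on a curve $c'$,
\begin{equation}\label{eq_hom}
\begin{aligned}
\Hom^*(Z,X)\neq0&\iff c^-\text{ crosses }c'&&\text{if $Z$ lies on an arc $c$},\\
\Hom^*(Z,X)\neq0&\iff\gamma\text{ crosses }c'\text{ or }X=Z&&\text{if }Z=B(\gamma,\mu).
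\end{aligned}
\end{equation}
For a finite set $Y$ of curve objects we write $\Delta(Y)$ for the set of curves enclosed by the underlying curves.

\begin{thm}\label{thm_fibre}
Let $Y$ be a finite set of curve objects and $X$ a curve object on a curve $c$. The following are equivalent:
\begin{itemize}
\item[$(1)$] $X\in\thick(Y)$;
\item[$(2)$] every $Z\in\mcF$ with $\Hom^*(Z,Y)=0$ satisfies $\Hom^*(Z,X)=0$;
\item[$(3)$] $X\in Y$ or $c\in\Delta(Y)$.
\end{itemize}
Conditions $(1)$ and $(2)$ are equivalent for arbitrary objects $X$ and $Y$ of $\mcF$.
\end{thm}
\begin{proof}
Clearly (1) implies (2). Assume (2), and suppose $c\notin\Delta(Y)$. By Lemma~\ref{lem_dense} there is a tame line $\ell$ which crosses no curve of $Y$ and either crosses or lifts $c$. Suppose it crosses $c$. If $\ell$ joins two stops, let $Z$ be the object on the corresponding arc. If $\ell$ is an axis, let $Z$ be a curve object on it which is not in $Y$. By \eqref{eq_hom} this contradicts (2). So $\ell$ lifts $c$, and (2) applied to $Z=X$ gives $X\in Y$.

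Now assume $c\in\Delta(Y)$, and let $\mcH=\Hom^*(X,-)$, computed in $\mcF/\thick(Y)$. It vanishes on $Y$, so by Lemma~\ref{lem_vanishing} no line in its support crosses a curve of $Y$. Hence no such line crosses or lifts $c$, and the same lemma gives $\mcH(X)=0$. Thus (3) implies (1). The final claim follows from Proposition~\ref{prop_objects}.
\end{proof}

\subsection{Degenerations of bands}

The next lemma lets the parameter of a band tend to zero in such a way that the limit lies on a prescribed witness. It is stated over $\Lambda$ itself because we shall need it in graded families.

\begin{lem}\label{lem_degeneration}
Let $c$ be a witness for $g$. There are morphisms $\varphi_0$ and $\varphi_1$ in $\Perf\Lambda$, with the same source and target and of degrees $0$ and $2w(g)$, with the following properties in $\mcF$. The cone of $\varphi_0$ is a curve object on $c$. For every $\lambda\in K^\times$, the cone of $\varphi_0-\lambda\varphi_1$ is a non-zero sum of shifts of $B(g,\lambda)$.
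\end{lem}
\begin{proof}
If $c$ is the arc $(a,ga)$, take $\alpha_g$ and $\beta_g$ for a pair $(a,b)$ and use \eqref{eq_square}. Otherwise let $h,a,b$ be as in Definition~\ref{defn_border}, and put
\begin{displaymath}
\varphi_0-\lambda\varphi_1=\begin{pmatrix}\alpha_g-\lambda\beta_g&\beta_g\\-\beta_h&\alpha_h\end{pmatrix}\colon X(a,b)\oplus\Sigma^{-2w}X(a,b)\longrightarrow X(ga,b)\oplus\Sigma^{-2w}X(ha,b),
\end{displaymath}
where $w=w(g)$. The degrees are correct because $w(h)=-w$.

Let $f\colon X(ha,b)\to X(ga,b)$ be the canonical map. Let $f'\colon X(ga,b)\to X(ha,b)$ correspond, under $\theta_g$ and $\theta_h$, to the canonical map $X(a,g^{-1}b)\to X(a,h^{-1}b)$. Then $f\alpha_h=\alpha_g$ and $f'\beta_g=\beta_h$, while the two inequalities \eqref{eq_witness} give $f\beta_h=0$ and $f'\alpha_g=0$. For $\lambda\neq0$, subtract $\lambda^{-1}f$ times the second row from the first, and then $\lambda^{-1}f'$ times the first row from the second. The result is
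\begin{displaymath}
\begin{pmatrix}\alpha_g-\lambda\beta_g&-\lambda^{-1}(\alpha_g-\lambda\beta_g)\\0&\alpha_h-\lambda^{-1}\beta_h\end{pmatrix}.
\end{displaymath}
After a column operation we see that the cone is $B(g,\lambda)\oplus B(h,\lambda^{-1})\cong B(g,\lambda)\oplus\Sigma B(g,\lambda)$.

For $\lambda=0$, identify $X(ha,b)$ with $X(a,h^{-1}b)$. By \eqref{eq_square} the first column has cone $X(ga,h^{-1}b)$. By the octahedral axiom, $\cone\varphi_0$ is the cone of the map to this object induced by the second column. Identify the source of that map with $X(h^{-1}a,h^{-1}b)$. The entries $\alpha_h$ and $\beta_g$ then contribute non-zero multiples of $\alpha_{gh}$ and $\beta_{gh}$ respectively. So $\cone\varphi_0\cong B(gh,\nu)$ for some $\nu\in k^\times$.
\end{proof}

\section{The classification theorem}\label{sec_main}

If $R=\mcO$ we now let $n$ tend to infinity. Sending $\rho_{2n}$ to $\rho_{2n}\rho_{2n+1}\rho_{2n+2}$ identifies the algebra $\Lambda_\mcO$ for $n$ with a corner of the algebra for $n+1$, compatibly with Lemma~\ref{lem_gentle}. The induced functors on $\mcP_A$ and $\mcF$ are fully faithful, commute with $\Psi$, and preserve string and band complexes. Likewise each disc embeds in the next, and a finite set of curves fills the same subsurface in both. In this case $D$, $\Lambda$, $\mcP_A$ and $\mcF$ will denote the unions. The preceding results pass to the unions, since generating an object or enclosing a curve involves only finitely many objects or curves.

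Let $H$ be the even part of $H^*(G,k)$ and put $V=\Proj H$. For a closed curve $\gamma$ let $s_0$ and $s_1$ be variables of degrees $0$ and $-2w(\gamma)$. Give both of them weight one in a second grading, in which $H$ has weight zero. Let $\PP_\gamma$ be the space of bihomogeneous primes of $H[s_0,s_1]$ containing neither $H^{>0}$ nor $(s_0,s_1)$. The fibres of $\PP_\gamma\to V$ are projective lines, and there are sections $0=\{s_1=0\}$ and $\infty=\{s_0=0\}$.

\begin{defn}\label{defn_configuration}
A \emph{configuration} on $V$ consists of a subsurface $\Delta_x$ for each $x\in V$ and a specialisation closed subset $W_\gamma\subseteq\PP_\gamma$ for each simple closed curve $\gamma$, subject to the following conditions.
\begin{itemize}
\item[(C1)] If $y$ lies in the closure of $x$, then $\Delta_x\subseteq\Delta_y$.
\item[(C2)] $W_\gamma$ contains the generic point of the fibre over $x$ if and only if $\gamma\in\Delta_x$. It contains the point $0$ (resp.\ $\infty$) of this fibre if and only if $\Delta_x$ borders $\gamma$ on the left (resp.\ right).
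\item[(C3)] Let $\Gamma_x$ be the set of simple closed curves $\gamma\notin\Delta_x$ such that $W_\gamma$ contains a point over $x$ other than $0$ and $\infty$. Then no curve in $\Gamma_x$ crosses a curve in $\Gamma_x\cup\Delta_x$.
\end{itemize}
Configurations are ordered by inclusion.
\end{defn}

\begin{thm}\label{thm_main}
Let $R=\mcO/t^n$ with $n\geq2$, or let $R=\mcO$ have characteristic zero. The lattice of thick submodules of $\strel RG$ is isomorphic to the poset of configurations on $\Proj H^*(G,k)$. If $G$ is a $p$-group, this is the lattice of all thick subcategories.
\end{thm}

We begin with an elementary abelian group $G=E$. The inclusion $S\subseteq H$ is finite and bijective on $K$-points, so we may use $S$ in place of $H$. We represent points of $V$ by non-zero $x\in K^r$, and points of $\PP_\gamma$ by pairs $(x,\lambda)$ with $\lambda=s_1/s_0\in\PP^1(K)$. The prime attached to such a $K$-point is generated by the homogeneous, or bihomogeneous, polynomials over $k$ vanishing there. Every point arises in this way. We write $z\rightsquigarrow z'$ if the point represented by $z'$ is in the closure of the one represented by $z$. Note that if $x\rightsquigarrow y$ and $\lambda$ is transcendental over $k(x)$, then $(x,\lambda)\rightsquigarrow(y,\mu)$ for every $\mu$.

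An object $M\in\mcP_S$ has fibres $M_x\in\mcF$, obtained by sending $u_i$ to $x_iu$; see Appendix~\ref{sec_appendix}. Choose a finite set $Y(M_x)$ of curve objects generating $\thick(M_x)$. By Theorem~\ref{thm_fibre}, the subsurface $\Delta(Y(M_x))$ consists of the curves all of whose curve objects lie in $\thick(M_x)$, so it is independent of the choice.

For a thick subcategory $\mcT\subseteq\mcP_S$, let $\mcT_x$ be the thick subcategory generated by the fibres of its objects, and put
\begin{displaymath}
\Delta_x(\mcT)=\bigcup_{M\in\mcT}\Delta(Y(M_x)).
\end{displaymath}
Let $W_\gamma(\mcT)$ consist of the points $(x,\lambda)$ with $\lambda\in K^\times$ and $B(\gamma,\lambda)\in\mcT_x$, together with the points $(x,0)$ and $(x,\infty)$ prescribed by (C2).

\begin{prop}\label{prop_necessary}
These data form a configuration.
\end{prop}
\begin{proof}
All the conditions pass to directed unions, so we may assume $\mcT=\thick(M)$. Put $Y_x=Y(M_x)$. We check that the data are stable under $\rightsquigarrow$, which also shows that they depend only on the underlying primes.

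Let $x\rightsquigarrow y$. We claim that a tame line crossing a curve of $Y_x$ crosses a curve of $Y_y$. For a line $c^-$ this follows from \eqref{eq_hom} and Lemma~\ref{lem_semicontinuity}. For a lift of a closed curve $\delta$, crossing a curve of $Y_x$ is equivalent by \eqref{eq_hom} to $\Hom^*(B(\delta,\lambda),M_x)\neq0$ for all $\lambda\in K^\times$. So we can apply Lemma~\ref{lem_semicontinuity} to $\cone(s_0\alpha_{g_\delta}-s_1\beta_{g_\delta})$, with $\lambda$ transcendental over $k(x)$. The claim and Lemma~\ref{lem_dense} give (C1).

Now let $(x,\lambda)\in W_\gamma$ and $(x,\lambda)\rightsquigarrow(y,\mu)$. If $\lambda\in\{0,\infty\}$ then $\mu=\lambda$, and $(y,\mu)\in W_\gamma$ by (C1). So let $\lambda\in K^\times$. Then $\Hom^*(B(\gamma,\lambda),M_x)\neq0$. By Theorem~\ref{thm_fibre} every tame line crossing $\gamma$ crosses a curve of $Y_x$, hence a curve of $Y_y$. If $\gamma$ itself crosses a curve of $Y_y$, then $\gamma\in\Delta_y$ and the whole fibre over $y$ lies in $W_\gamma$. Assume that it does not.

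If $\mu\in K^\times$, then $\Hom^*(B(\gamma,\mu),M_y)\neq0$ by Lemma~\ref{lem_semicontinuity}, so $B(\gamma,\mu)\in Y_y$ by \eqref{eq_hom}. Suppose $\mu=0$ and $\Delta_y$ does not border $\gamma$ on the left. Take a witness for $g_\gamma$ from Lemma~\ref{lem_collar}(2), applied to $Y_y$, and form $\cone(s_0\varphi_0-s_1\varphi_1)$ using Lemma~\ref{lem_degeneration}. Its fibre at $(x,\lambda)$ has a non-zero map to a shift of $M_x$. By \eqref{eq_hom}, its fibre at $(y,0)$ has no non-zero map to a shift of $M_y$. This contradicts Lemma~\ref{lem_semicontinuity}. The case $\mu=\infty$ is the same with $g_\gamma^{-1}$ in place of $g_\gamma$. So $W_\gamma$ is specialisation closed.

If $W_\gamma$ contains the generic point over $x$, it contains the whole fibre. As $Y_x$ is finite, Theorem~\ref{thm_fibre} then gives $\gamma\in\Delta_x$. The converse is clear, so (C2) holds. Finally, a curve in $\Gamma_x$ underlies a member of $Y_x$ and is not enclosed by $Y_x$. So it crosses no curve of $Y_x$, and hence no curve enclosed by $Y_x$. This is (C3).
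\end{proof}

\begin{prop}\label{prop_realise}
Every configuration comes from a unique thick subcategory of $\mcP_S$ containing $\Lambda\otimes k$, and this bijection is an isomorphism of posets.
\end{prop}
\begin{proof}
Given a configuration, let $\mcG_x\subseteq\mcF$ be the thick subcategory generated by the curve objects on $\Delta_x$ and the $B(\gamma,\lambda)$ with $(x,\lambda)\in W_\gamma$. If the configuration comes from $\mcT$, then $\mcG_x=\mcT_x$ by Proposition~\ref{prop_objects}, since arcs and non-simple closed curves enclose themselves. The fibre of $\Lambda\otimes k$ at the origin generates $\mcF$. So Lemma~\ref{lem_detection} shows that $\mcT$ is determined by its configuration and that inclusions are reflected.

For an arbitrary configuration, (C3) and Lemma~\ref{lem_pieces} show that the curves enclosed by finitely many generators of $\mcG_x$ are exactly those in $\Delta_x$. By Theorem~\ref{thm_fibre}, $\mcG_x$ contains no curve objects other than its generators. It therefore suffices to prove that
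\begin{displaymath}
\mcT=\{M\in\mcP_S\mid M_y\in\mcG_y\text{ for all }y\neq0\}
\end{displaymath}
satisfies $\mcT_x=\mcG_x$. If an arc $(a,b)$ is in $\Delta_x$, then $X(a,b)\otimes\Kos(\overline x)$ lies in $\mcT$ by (C1), and its fibre at $x$ has $X(a,b)$ as a summand.

It remains to treat a generator $B(\gamma,\lambda_0)\in\mcG_x$, where $\gamma$ need not be simple. Let $W\subseteq\PP_\gamma$ be the closure of $(x,\lambda_0)$. Either $W\subseteq W_\gamma$ or $\gamma\in\Delta_x$. In both cases (C1) and (C2) give the following for $(y,\lambda)\in W$:
\begin{itemize}
\item[(a)] if $\lambda\in K^\times$, then $B(\gamma,\lambda)\in\mcG_y$;
\item[(b)] if $\lambda=0$ (resp.\ $\infty$), then $\Delta_y$ borders $\gamma$ on the left (resp.\ right);
\item[(c)] if $(y,\mu)\in W$ for infinitely many $\mu$, then $\gamma\in\Delta_y$.
\end{itemize}
For (c), note that the closed set $W$ then contains the whole fibre. We construct a suitable object over $\PP_\gamma$ and push it forward to $V$.

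Put $A=S[s_0,s_1]$, with its weight grading. Let $\mcG_y'\subseteq\mcG_y$ be the thick subcategory generated by those curve objects on $\Delta_y$ that come from $\Perf\Lambda$. Call $N\in\mcP_A$ \emph{good} at $z=(y,\lambda)\in\PP_\gamma$ if
\begin{displaymath}
\begin{cases}
N_z=0&\text{when }z\notin W,\\
\thick(N_z)=\thick(B(\gamma,\lambda))&\text{when }z\in W\text{ and }\lambda\in K^\times,\\
N_z\in\mcG'_y&\text{when }z\in W\text{ and }\lambda\in\{0,\infty\}.
\end{cases}
\end{displaymath}
Let $Z_1,\dots,Z_l$ be the irreducible components of $W\cap\{s_0s_1=0\}$. The object $\cone(s_0\alpha_{g_\gamma}-s_1\beta_{g_\gamma})\otimes_A\Kos(W)$ is good outside their union.

Suppose that $N$ is good outside $Z_i\cup\dots\cup Z_l$. By symmetry we may assume that the generic point of $Z_i$ is $(y_i,0)$. By (b) and Lemma~\ref{lem_collar}(1), $\Delta_{y_i}$ contains a witness for $g_\gamma$. Take $\varphi_0,\varphi_1$ for this witness from Lemma~\ref{lem_degeneration}. Let $\mcN\subseteq\mcP_A$ be the thick subcategory generated by the twists of
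\begin{displaymath}
\cone(s_0\varphi_0-s_1\varphi_1)\otimes_A\Kos(W)
\end{displaymath}
and of all $X\otimes\Kos(\overline z)$, where $z=(y,\lambda)\in W$ has $\lambda\in\{0,\infty\}$ and $X\in\Perf\Lambda$ gives a curve object on $\Delta_y$. Wherever $N$ is good we have $N_z\in\mcN_z$. For $z=(y,0)\in Z_i$ we have $\mcN_z\subseteq\mcG'_y$, by (C1). Lemma~\ref{lem_extension} gives $N'\in\mcN$ with $N'_z\cong N_z\oplus\Sigma N_z$ at all points of $\PP_\gamma$ outside $Z_i\cup\dots\cup Z_l$. So $N'$ is good at these points and also on $Z_i$. By induction there is an object $N$ which is good everywhere.

Let $R\Gamma N$ be the weight zero part of the \v{C}ech complex $N[s_0^{-1}]\oplus N[s_1^{-1}]\to N[(s_0s_1)^{-1}]$. It lies in $\mcP_S$, as one checks on twists of free modules, and its formation commutes with taking fibres over $S$. Put $M=R\Gamma N\oplus R\Gamma(N(1))$. The cone of
\begin{displaymath}
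s_1-\lambda_0s_0\colon(R\Gamma N)_x\longrightarrow R\Gamma(N(1))_x
\end{displaymath}
is $N_{(x,\lambda_0)}$, so $B(\gamma,\lambda_0)\in\thick(M_x)$.

Finally we check that $M\in\mcT$. Fix $y\neq0$. By (a), (c) and Theorem~\ref{thm_fibre}, there is a single object $Y\in\mcG_y$ with $N_{(y,\lambda)}\in\thick(Y)$ for all $\lambda\in\PP^1(K)$. Let $Z\in\mcF$ satisfy $\Hom^*(Z,Y)=0$. Then $\RHom(Z,N\otimes^{\mathbf L}_S\KK)$ is a perfect dg module over $\KK[s_0,s_1]$ whose fibres away from the origin vanish. So $s_0$ and $s_1$ are nilpotent on its cohomology, and its \v{C}ech complex is acyclic. Hence $\Hom^*(Z,M_y)=0$. Theorem~\ref{thm_fibre} now gives $M_y\in\thick(Y)\subseteq\mcG_y$.
\end{proof}

To pass to a general group we need naturality in $E$. For a module $M$ write $M_x=(\Psi M)_x$.

\begin{lem}\label{lem_natural}
The subcategory $\thick(M_x)$ depends only on the $K$-point $x$ of $H^*(E,k)$, and not on the basis of $E$. If $x$ is the image of a point $x'$ for a subgroup $E'$, then $\thick(M_x)=\thick((\Res_{E'}M)_{x'})$.
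\end{lem}
\begin{proof}
By Theorem~\ref{thm_fibre}, $\thick(M_x)$ is determined by the class of $Z\in\mcF$ with $\Hom^*(Z,M_x)\neq0$. As in Lemma~\ref{lem_semicontinuity}, this condition says that $x$ is in the support of the cohomology of $\RHom(Z,\RHom_{kE}(k,\Phi M)\otimes\KK)$ over $S\otimes\KK$. That description involves no basis.

For the second claim we may therefore assume that $E'$ is generated by $g_1,\dots,g_{r-1}$ and that $x_r=0$. Setting $u_r=0$ in \eqref{eq_psi} gives the functor $\Psi$ for $E'$, applied to the cone of $z_r$ on $\Res_{E'}\Phi M$. Since $z_r$ is nilpotent, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For elementary abelian groups, combine Theorem~\ref{thm_comparison} with Propositions~\ref{prop_necessary} and~\ref{prop_realise}. By Lemma~\ref{lem_natural}, restriction along an injective map $E'\to E$ corresponds to pulling back configurations. So by Lemma~\ref{lem_elementary}, thick submodules of $\strel RG$ correspond to compatible families of configurations for the elementary abelian $p$-subgroups.

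By Quillen's stratification theorem \cite{Quillen}, the set of $K$-points of $H^*(G,k)$ is the colimit of the corresponding sets for these subgroups, and the restriction maps are finite. Hence $V$ and $\PP_\gamma$ are the colimits of their analogues for the subgroups, along closed maps. Specialisation closed subsets therefore correspond to compatible families of such subsets. We apply this to the $W_\gamma$ and to the sets $\{x\mid c\in\Delta_x\}$. Conditions (C2) and (C3) are unaffected, since the maps between fibres are surjective and preserve and reflect $0$, $\infty$ and the generic point. So compatible families of configurations are the same as configurations on $V$.
\end{proof}

\subsection{Applications: the integers and coefficients of length two}

Configurations make no reference to $\mcO$ beyond its residue field. This gives the second half of the next result.

\begin{cor}\label{cor_integers}
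For any finite group $G$, the lattice of thick submodules of $\strel\ZZ G$ is the product, over the primes $p$ dividing $|G|$, of the posets of configurations on $\Proj H^*(G,\mathbb{F}_p)$ for the disc with infinitely many punctures. Moreover, $\strel(\ZZ/p^n)G$ and $\strel(\mathbb{F}_p[t]/t^n)G$ have isomorphic lattices of thick submodules. For a $p$-group both statements concern all thick subcategories.
\end{cor}
\begin{proof}
The morphism groups in $\strel\ZZ G$ are the Tate cohomology groups $\widehat H^0(G,\Hom_\ZZ(M,N))$. They are killed by $|G|$ and commute with localisation. So the functor $\strel\ZZ G\to\prod_p\strel\ZZ_{(p)}G$ is fully faithful. Every object of the target is a summand of an object in the image, so the two categories have the same thick subcategories and submodules. Now apply Theorem~\ref{thm_main}.
\end{proof}

When $R=\mcO/t^2$ the topology can be eliminated. The twice punctured disc has a single simple closed curve $\gamma$, parallel to the boundary. Its subsurfaces are the whole disc, the four unions of components of $D\setminus\gamma$, and the once punctured monogons $D_i$. The latter are indexed by $i\in\ZZ$, as the powers of a half twist permute them simply transitively. Each $D_i$ crosses $\gamma$ and is a maximal proper subsurface. Putting $V_i=\{x\mid D_i\subseteq\Delta_x\}$ in Theorem~\ref{thm_main} gives the following.

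\begin{cor}\label{cor_two}
Let $G$ be a $p$-group. The thick subcategories of $\strel(\mcO/t^2)G$ correspond to collections of specialisation closed subsets $W\subseteq\PP_\gamma$ and $V_i\subseteq V$, for $i\in\ZZ$, such that each $x\in V$ satisfies one of the following:
\begin{itemize}
\item[$(1)$] $W$ contains the fibre over $x$, and $x$ lies in every $V_i$;
\item[$(2)$] $W$ does not contain the fibre over $x$, and $x$ lies in at most one of the sets $V_i$ and the image of $W$.
\end{itemize}
\end{cor}

\begin{ex}
Take $R=\ZZ/p^2$ and $G=C_p$, the example considered in \cite[Section~3.1]{BS}. Then $V$ is a point and $\PP_\gamma=\PP^1_{\mathbb{F}_p}$. The thick subcategories correspond to the specialisation closed subsets of the projective line, together with a family indexed by $\ZZ$ whose members are both minimal non-zero and maximal proper. This is also the lattice of thick subcategories of $\sfD^b(\PP^1_{\mathbb{F}_p})$, where the extra family is generated by the line bundles. The affine line found in \cite{BS} appears as the interval above a rational point.
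\end{ex}

\appendix
\section{Three lemmas on thick subcategories in families}\label{sec_appendix}

The arguments here are adapted from Neeman \cite{NeemanD} and Thomason \cite{Thomason}; see also \cite{AS,CI}. Let $A$ be a polynomial ring over $k$ on finitely many variables of even degree, and let $\mcP_A=\Perf(\Lambda\otimes A)$. We allow $A$ to have a second grading by weights. In that case modules are weight graded, ``homogeneous'' refers to both gradings, and thick and localising subcategories are closed under twists.

A $K$-point $z$ of $A$ gives a map $A\to\KK$, sending $f$ to $z(f)u^{|f|/2}$. The \emph{fibre} of $M\in\mcP_A$ is $M_z=M\otimes^{\mathbf L}_A\KK\in\mcF$. When there are weights, we may equivalently use the map to $\KK[\tau^{\pm1}]$, where $\tau$ records the weight. For a thick subcategory $\mcT$, let $\mcT_z$ be the thick subcategory generated by the fibres of its objects. For a closed set $Z$ defined by a homogeneous ideal, let $\Kos(Z)$ be the Koszul complex on homogeneous generators of that ideal. Its fibre at $z$ is a sum of shifts of $\KK$, and is non-zero exactly when $z\in Z$.

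\begin{lem}\label{lem_semicontinuity}
For $M,N\in\mcP_A$, the set of $z$ with $\Hom^*(N_z,M_z)\neq0$ is the zero set of a homogeneous ideal of $A$.
\end{lem}
\begin{proof}
The spaces $1_i\Lambda1_j$ are finite dimensional, so $\RHom(N,M)$ is a perfect dg $A$-module, and its fibre at $z$ is $\RHom(N_z,M_z)$. By Nakayama's lemma, the fibre of a perfect dg module is non-zero exactly on the support of its cohomology.
\end{proof}

\begin{lem}\label{lem_detection}
Let $\mcT\subseteq\mcP_A$ be thick. If $M_z\in\mcT_z$ for all $z$, then $M\in\mcT$.
\end{lem}
\begin{proof}
Let $\mathcal{L}$ be the localising subcategory generated by $\mcT$. The dg $A$-modules $L$ with $M\otimes^{\mathbf L}_AL\in\mathcal{L}$ form a localising subcategory $\mathcal{L}'$ of $\sfD(A)$. By hypothesis and restriction of scalars, $\mathcal{L}'$ contains the graded field $\KK$, or $\KK[\tau^{\pm1}]$, attached to each $z$. The graded residue field at any homogeneous prime is a summand of one of these.

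Suppose that $I$ is maximal among homogeneous ideals with $A/I\notin\mathcal{L}'$. A prime filtration of $A/I$ shows that $I$ is prime. The quotient of its graded residue field by $A/I$ is a union of modules filtered by shifts and twists of modules $A/J$ with $J\supsetneq I$. So $A/I\in\mathcal{L}'$, a contradiction. Thus $A\in\mathcal{L}'$ and $M\in\mathcal{L}$. As $M$ is compact, it lies in $\mcT$.
\end{proof}

\begin{lem}\label{lem_extension}
Let $Z\subseteq\Spec A$ be defined by a homogeneous ideal and let $\mcT\subseteq\mcP_A$ be thick. Suppose that $N\in\mcP_A$ satisfies $N_z\in\mcT_z$ for all $z\notin Z$. Then there is $N'\in\mcT$ with $N'_z\cong N_z\oplus\Sigma N_z$ for all $z\notin Z$.
\end{lem}
\begin{proof}
Let $\mathcal{Z}$ be the thick subcategory generated by the objects $1_i\Lambda\otimes\Kos(Z)$. By Lemma~\ref{lem_detection}, $N\in\thick(\mcT,\mathcal{Z})$. A map from $X\in\mcT$ to an object of $\mathcal{Z}$ factors through the tensor product of $X$ with a Koszul complex on high powers of the equations of $Z$, and this lies in $\mcT\cap\mathcal{Z}$. So $\mcT/(\mcT\cap\mathcal{Z})\to\mcP_A/\mathcal{Z}$ is fully faithful. Its essential image is therefore a triangulated subcategory, and it contains $N\oplus N''$ for some $N''$. It then also contains the cone of the endomorphism $0\oplus1$ of this object, which is $N\oplus\Sigma N$. The fibre functors at points outside $Z$ factor through $\mcP_A/\mathcal{Z}$, and the lemma follows.
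\end{proof}

\end{document}
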